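\documentclass[12pt,twoside]{amsart}
\usepackage{times,a4wide,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Pro}{{\mathbb P}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title[The rate of convergence in the circular law]{The increment of the argument and the rate of convergence in the circular law.}
\author{Claude}
\date{Autonomous unpublished manuscript}

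\begin{document}

\begin{abstract}
We show that the Kolmogorov distance between the circular law and the empirical spectral distribution of an $N\times N$ matrix with iid complex entries is at most $N^{-3/4+\eps}$, with overwhelming probability. The exponent is optimal, and the previous bound was $N^{-1/2+\eps}$. The same estimate holds uniformly over all half-planes, where no configuration of $N$ points can do better than $N^{-3/4}$. The proof rests on a bound for the increment of the argument of the characteristic polynomial along curves, which may cross or touch the edge of the spectrum.
\end{abstract}
\maketitle

Let $\chi$ be a complex random variable with finite moments of all orders, such that
\begin{equation}\label{eq:chi}
 \E[\chi]=\E[\chi^2]=0,\qquad \E[|\chi|^2]=1 .
\end{equation}
Let $X=(x_{ab})$ be an $N\times N$ matrix of independent copies of $\chi$, and let $\lambda_1,\dots,\lambda_N$ be the zeroes of $f(z)=\det(X-z)$. The circular law \cite{Bai,TV08} says that $\mu_N=\frac1N\sum_j\delta_{\lambda_j/\sqrt N}$ tends to the uniform probability measure $\mu_\infty$ on the unit disc. In its classical form this is a statement about distribution functions, namely that the Kolmogorov distance
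\[
 d_K(\mu_N,\mu_\infty)=\sup_{x,y\in\R}\big|(\mu_N-\mu_\infty)\{\re z\le x,\ \im z\le y\}\big|
\]
tends to zero. We are interested in how fast it does so.

Tao and Vu \cite{TV08} obtained the rate $N^{-c}$ for some $c>0$. Using the local circular law \cite{BYY,TV15,AEK18,AEK21}, G\"otze and Jalowy \cite{GJ} obtained $N^{-1/2+\eps}$, which to our knowledge is the best bound to date. This is also the rate for $N$ independent points. It is the natural limit of local laws, since about $\sqrt N$ eigenvalues lie within one spacing of a given line, and a local law does not tell on which side of the line they fall. We will see that the correct exponent is $3/4$.

\begin{defn}
An event holds \emph{with overwhelming probability} if, for every $D$, its probability exceeds $1-N^{-D}$ for large $N$. We write $Z\prec\Lambda$, or $Z=O_\prec(\Lambda)$, if for every $\eps>0$ we have $|Z|\le N^\eps\Lambda$ with overwhelming probability. When $Z$ and $\Lambda$ depend on parameters, the threshold for $N$ must not depend on them.
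\end{defn}

Denote by $\cA_k$ the family of all intersections of at most $k$ sets, each of which is a half-plane or a disc of radius at most $\frac12$.

\begin{thm}\label{thm:main}
For every fixed $k$,
\begin{equation}\label{eq:main}
 \sup_{\Omega\in\cA_k}|\mu_N(\Omega)-\mu_\infty(\Omega)|\prec N^{-3/4}.
\end{equation}
In particular $d_K(\mu_N,\mu_\infty)\prec N^{-3/4}$.
\end{thm}

No density is assumed for $\chi$, and the sets need not stay away from the unit circle. The statement is sharp in the following respects.
\begin{enumerate}
\item[(i)] For Gaussian $\chi$, the number of eigenvalues of $X/\sqrt N$ in a fixed square inside the disc is a sum of independent Bernoulli variables, with variance of order $\sqrt N$ (see \cite{HKPV,LMO}). So the exponent for $d_K$ cannot be improved.
\item[(ii)] For any $N$ points the supremum over half-planes is at least $cN^{-3/4}$. This is the answer, due to Beck \cite{Be} and Alexander \cite{Al}, to Roth's problem on segments of a disc; we recall a proof in Section~\ref{sec:sets}. Hence, for every $\chi$, the left-hand side of \eqref{eq:main} equals $N^{-3/4+o(1)}$ with overwhelming probability. We do not prove a lower bound for $d_K$ itself for every $\chi$.
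\item[(iii)] The condition $\E[\chi^2]=0$ cannot be dropped, because a real Gaussian matrix has about $\sqrt N$ real eigenvalues \cite{EKS}. Nor can we allow all discs: the unit disc itself forces the rate $N^{-1/2}$ in the Gaussian case \cite{GJ}.
\end{enumerate}

The closest result for general entries is that of Cipolloni, Erd\H os and Kolupaiev \cite{CEK}. For one smooth domain $\Omega$ compactly contained in the disc they bound the variance of $N\mu_N(\Omega)$ by $N^{1-1/40+\eps}$. This corresponds to typical fluctuations of $\mu_N(\Omega)$ of size at most $N^{-1/2-1/80+\eps}$. Besides a better exponent, Theorem~\ref{thm:main} requires control of all moments, of the mean, and of the spectral edge.

Our starting point comes from the work of Buckley and Sodin \cite{BS} on the Gaussian entire function (see also \cite{NSV}). They replace the number of zeroes in a domain by the increment of the argument along a curve that need not be closed. This observable is additive, it is the flux of the gradient of $\log|f|$, and distant arcs are nearly orthogonal, so its fluctuations are governed by length. For us open curves are essential, since we cut a boundary into pieces according to their distance from the edge and treat each piece at its own scale.

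\begin{defn}\label{def:curve}
Fix a constant $C_0$. A \emph{curve} is an oriented arc $\Gamma$, possibly closed, of the boundary of a convex set, such that $\Gamma\subset\{|z|\le5\sqrt N\}$ and
\begin{equation}\label{eq:tang}
 \mathrm{length}\big\{z\in\Gamma\colon \big||z|-\sqrt N\big|\le r\big\}\le C_0\,r^{1/2}N^{1/4}\qquad\text{for all }r>0 .
\end{equation}
We write $\Delta(\Gamma)=\int_\Gamma\im\big(\frac{f'}{f}\,dz\big)$ for the increment of the argument of $f$ along $\Gamma$.
\end{defn}

Condition \eqref{eq:tang} permits quadratic tangency with the edge. It holds, with an absolute constant, for segments and for circles of radius at most $\frac23\sqrt N$. Put
\[
 \cU(z)=\begin{cases}N\log N-N+|z|^2,&|z|\le\sqrt N,\\ N\log|z|^2,&|z|>\sqrt N.\end{cases}
\]

\begin{thm}\label{thm:arg}
Uniformly in the curve $\Gamma$,
\[
 \Delta(\Gamma)-\im\int_\Gamma\partial_z\cU\,dz\prec N^{1/4}.
\]
\end{thm}

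Here is the plan of the proof. The Wiener chaos expansion of \cite{BS} is not available, and we use a heat flow instead. We average $\log|f|$ over a Gaussian perturbation of $X$ of variance $t$, and at the same time lower the variance of the entries of $X$ by the same amount, keeping their third moments fixed. The two changes cancel to leading order. What is left is the squared gradient of the smoothed increment, a double integral over $\Gamma\times\Gamma$ whose kernel is concentrated near the diagonal by a theorem of Cipolloni, Erd\H os and Xu \cite{CEX}. The main new tools are an exact formula for the Gaussian average (Lemma~\ref{lem:formula}) and derivative bounds that hold for every matrix and every $t$ (Lemma~\ref{lem:smooth}). They let us continue the flow far below the spacing of the eigenvalues. Regularising the determinant by a Gaussian flow goes back to \'Sniady \cite{Sn}, and moment matching for non-Hermitian matrices to Tao and Vu \cite{TV15}.

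We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $N$, and $a\simeq b$ if also $b\lesssim a$. The letter $\delta$ stands for a positive exponent that can be taken arbitrarily small. The operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_\HS$, and $e_{ab}$ are the matrix units. The Wirtinger derivatives in the entry $(a,b)$ are $\partial_{ab}$ and $\db_{ab}$, and $\cL=\sum_{a,b}\partial_{ab}\db_{ab}$. An \emph{$(a,b)$-modification} of a matrix is obtained by replacing that entry with a number of modulus at most $N^\delta$.

\section{Preliminary lemmas}

For an $N\times N$ matrix $Y$ put $A=Y^*Y$. Let $\sigma_1\le\dots\le\sigma_N$ be the singular values and $a_i=\sigma_i^2$. Choose orthonormal bases with $Yr_i=\sigma_il_i$, and put $o_{ij}=l_i^*r_j$. For $u>0$ define
\begin{gather*}
 P_u=(Y^*Y+u)^{-1/2},\qquad Q_u=(YY^*+u)^{-1/2},\qquad B_u=P_u^2Y^*,\\
 p(u)=\det(A+u),\qquad T(u)=\tr P_u^2,\qquad \|h\|_u=\|Q_u^{1/2}hP_u^{1/2}\|_\HS .
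\end{gather*}

\subsection{Resolvent estimates}\label{sec:res}
Take $Y=X-z$. Put $\kappa_z=1-|z|^2/N$, and let $\tau=\tau(u)$ be the positive solution of
\begin{equation}\label{eq:dyson}
 N(1+\kappa_z\tau)=u\tau(1+\tau)^2 .
\end{equation}
We quote three results. In the references the matrix is divided by $\sqrt N$, the spectral parameter is $i\eta$ with $\eta^2=u/N$, and the solution of the Dyson equation is $i\eta\tau$.
\begin{enumerate}
\item[(R1)] \emph{The local law} (\cite{AEK18,AEK21}, see also \cite[Section 3.1]{CEX}). Uniformly in $|z|\le10\sqrt N$,
\[
 T(u)-\tau(u)\prec\frac1u\quad(u>0),\qquad (P_u^2)_{aa}+(Q_u^2)_{aa}\prec\frac1{\sqrt{Nu}}\quad(u\ge1/N).
\]
Below the spacing of the singular values these follow from the usual statements, because $uP_u^2$ and $uQ_u^2$ increase with $u$.
\item[(R2)] \emph{Decay of overlaps} (the upper bound in the two-resolvent law of \cite[Section 3]{CEX}). Let primes refer to a second point $z'$. Uniformly in $|z|,|z'|\le\sqrt N$ and $u,u'\le N$ with $u\tau(u)\ge N^\delta$ and $u'\tau'(u')\ge N^\delta$,
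\[
 \sqrt{uu'}\,\tr\big(P_u^2P_{u'}'^2+Q_u^2Q_{u'}'^2\big)\prec\frac N{|z-z'|^2}.
\]
\item[(R3)] \emph{The least singular value} (\cite[Theorem 2.1]{TV08}). For every $D$ there is $C$ such that $\Pro\{\sigma_1\le N^{-C}\}\lesssim N^{-D}$ for $|z|\le10\sqrt N$.
\end{enumerate}
The first two depend on the law of $\chi$ only through \eqref{eq:chi} and bounds on its moments. Resolvents are Lipschitz in $z$ and in $u\ge N^{-C}$ with a polynomial constant. By a net argument, our bounds for them therefore hold simultaneously for all values of these parameters, and we use this freely.

Fix a small $\eps>0$. Given $N^\eps\le d\le\sqrt N$ put
\[
 \kappa=\frac d{\sqrt N},\qquad u_0=\frac1{N\kappa},
\]
and say that $z$ has \emph{depth} $d$ if $\kappa_z\simeq\kappa$. For such $z$ and $u\le N$, equation \eqref{eq:dyson} gives
\begin{equation}\label{eq:tau}
 \tau\gtrsim1,\qquad \frac13\le-\frac{\partial\log\tau}{\partial\log u}\le1,\qquad \frac{u\tau^2}N\simeq\kappa+\frac1\tau .
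\end{equation}
The last relation implies $u\tau\gtrsim(u/u_0)^{1/2}$ and, since $u_0d^2=\kappa$,
\begin{equation}\label{eq:tau2}
 \tau(u_0m^2)\simeq\frac1{u_0m}\qquad\text{for }0<m\le d^2 .
\end{equation}

\begin{lemma}\label{lem:weights}
Let $z,z'$ have depth $d$, and write $P=P_{u_0}$ and $Q=Q_{u_0}$. Then
\[
 P_{aa}+Q_{aa}\prec N^{-1/2},\qquad \tr PP'+\tr QQ'\prec N|z-z'|^{-2}.
\]
\end{lemma}
\begin{proof}
For $v\le N$ the spectral theorem gives
\begin{equation}\label{eq:dyadic}
 P_v\lesssim N^{-1/2}+\sum_{u\in\{v,4v,16v,\dots\},\ u\le N}\sqrt u\,P_u^2 ,
\end{equation}
and likewise for $Q_v$. Take $v=N^{2\delta}u_0$, note that $P\le N^\delta P_v$, and apply (R1) and (R2).
\end{proof}

\begin{lemma}\label{lem:lr}
If $z$ has depth $d$, then $\tr P_{u_0}Q_{u_0}\prec1$, and
\[
 \tr B_u+\frac{\bar z\,\tau(u)}{1+\tau(u)}\prec d^{-1/2}\qquad\text{for }u\simeq u_0d^2 .
\]
\end{lemma}
In the bulk, that is for $d\simeq\sqrt N$, estimates of this kind are due to Cipolloni, Erd\H os, Henheik and Schr\"oder \cite{CEHS}. We need them up to the edge, and prove the lemma in Section~\ref{sec:lr}.

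\subsection{The logarithmic potential}
Write $L_0(Y)=\log|\det Y|^2$, so that $f'/f=\partial_zL_0(X-z)$.

\begin{lemma}\label{lem:pot}
For each $|z|\le10\sqrt N$ we have $L_0(X-z)-\cU(z)\prec1$. If $z$ has depth $d$, then also $\log p(u_0)-\cU(z)\prec1$.
\end{lemma}
\begin{proof}
Put $I(u)=N\log\big(u(1+\tau)^2+|z|^2\big)-u\tau^2$. By \eqref{eq:dyson} we have $I'=\tau$, $I(0+)=\cU(z)$ and $\tau\le\min(N/u,\sqrt{N/u})$. Also $(\log p)'=T$, and at $u=N^4$ both $I$ and $\log p$ equal $N\log u+O_\prec(1)$. Now integrate $T-\tau$. On the event $\sigma_1\ge N^{-C}$ from (R3), the range $u\le N^{-2C-1}$ contributes $O(1)$. The rest is $O_\prec(1)$ by (R1). Finally $I(u_0)-I(0+)\lesssim1$ by \eqref{eq:tau2}.
\end{proof}

\begin{rem}
The average of $|L_0-\cU|$ over any fixed disc of radius at least $1$ in $\{|z|\le10\sqrt N\}$ is also $O_\prec(1)$. Indeed, with overwhelming probability the set where $|L_0-\cU|>N^\delta$ has area at most $N^{-D}$, by Fubini, and the $L^2$ norm of $L_0-\cU$ on the disc is at most $N^C$.
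\end{rem}

The next lemma is a form of a classical estimate; compare \cite{NSV}.

\begin{lemma}\label{lem:local}
Let $\varphi$ be subharmonic in the disc $D=D(z_0,4r)$, and suppose that $r^{-2}\int_D|\varphi-\cU|+\int_D\nabla^2\cU\le M$. Then, for every curve $\Gamma$,
\[
 \int_{\Gamma\cap D(z_0,r)}\big|\im\big(\partial_z(\varphi-\cU)\,dz\big)\big|\lesssim M .
\]
\end{lemma}
\begin{proof}
Put $\psi=\varphi-\cU$. Testing the positive measure $\nabla^2\varphi$ against a cut-off function shows that $\nabla^2\psi$ has total variation $O(M)$ in $D(z_0,2r)$. In that disc $\psi$ is the potential of this measure, with kernel $\frac1{2\pi}\log(|z-\zeta|/r)$, plus a harmonic function. The latter has mean modulus $O(M)$, hence gradient $O(M/r)$ in $D(z_0,r)$. By convexity, $\Gamma\cap D(z_0,r)$ has length at most $2\pi r$, and $\int_\Gamma|\im\frac{dz}{z-\zeta}|\le2\pi$ for every $\zeta$.
\end{proof}

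\subsection{Gaussian averages}
In this subsection $Y$ is an arbitrary deterministic matrix. Let $\cG$ have iid standard complex Gaussian entries, and put
\[
 L_t(Y)=\E\big[L_0(Y+\sqrt t\,\cG)\big].
\]
For $t>0$ this function is smooth and plurisubharmonic, and $\partial_tL_t=\cL L_t$. Let $\xi_1,\dots,\xi_N$ be independent exponential variables of mean one, and put $T^\xi(u)=\sum_i\xi_i/(u+a_i)$. Let $\omega$ be the least $u\ge0$ for which $T^\xi(u)\le1/t$.

\begin{lemma}\label{lem:formula}
For every $Y$ and $t>0$,
\begin{equation}\label{eq:formula}
 L_t(Y)=\E\Big[\max_{u\ge0}\Big(\sum_i\xi_i\log(u+a_i)-\frac ut\Big)\Big].
\end{equation}
The maximum is attained at $\omega$. Consequently, with $Y=X-z$ in the second formula,
\begin{equation}\label{eq:derivs}
 t\,\partial_tL_t=\frac{\E[\omega]}t\ge e^{-a_1/t},\qquad
 \partial_zL_t=-\E\Big[\sum_i\frac{\xi_i\sigma_io_{ii}}{\omega+a_i}\Big],
\end{equation}
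where the expectations are over $\xi$ only.
\end{lemma}
\begin{proof}
The function being maximised is concave, with derivative $T^\xi-1/t$, so its maximum is at $\omega$. Hence the $t$-derivative of the right-hand side of \eqref{eq:formula} is $\E[\omega]/t^2$. Both sides are continuous in $Y$, and for invertible $Y$ both tend to $L_0(Y)$ as $t\to0$. By scaling it is thus enough to show that $\cL L_1=\E[\omega]$ when $t=1$.

By the Poincar\'e--Lelong formula, $\cL L_0$ is $\pi$ times the area measure of the hypersurface $\{\det M=0\}$. Parametrise its regular part by the line $\ker M$, spanned by a unit vector $x$, and the restriction $M'$ of $M$ to $x^\perp$. Moving the kernel by $dx\in x^\perp$ changes $Mx$ by $-M'dx$, so the Jacobian is $\det(M'^*M')$. The projective space has volume $\pi^{N-1}/(N-1)!$. Therefore
\[
 \cL L_1(Y)=\frac1{(N-1)!}\,\E\Big[e^{-x^*Ax}\det\big((Y'+\cG')^*(Y'+\cG')\big)\Big],
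\]
where $x$ is uniform on the sphere and primes denote restriction to $x^\perp$. Expand the determinant by Cauchy--Binet, and use that distinct minors of $\cG'$ are orthogonal. Writing $s_j$ for the $j$th elementary symmetric function of the eigenvalues of $Y'^*Y'$, the mean of the determinant given $x$ is
\[
 \sum_j(N-j)!\,s_j=\int_0^\infty ue^{-u}\det(u+Y'^*Y')\,du=\int_0^\infty ue^{-u}p(u)\,x^*P_u^2x\,du .
\]
On the other hand, $\Pro\{\omega\le u\}$ is the standard Gaussian measure of the ellipsoid $\{g\in\C^N\colon|P_ug|\le1\}$. In the coordinates $x=P_ug$ this measure has density $\pi^{-N}p(u)e^{-x^*(A+u)x}$. As $u$ grows, the boundary moves in these coordinates with normal speed $\frac12x^*P_u^2x$. The sphere has area $2\pi^N/(N-1)!$, so the density of $\omega$ on $(0,\infty)$ is
\[
 \frac{e^{-u}p(u)}{(N-1)!}\,\E\big[e^{-x^*Ax}\,x^*P_u^2x\big].
\]
The last three displays give $\cL L_1=\E[\omega]$.

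The inequality in \eqref{eq:derivs} follows from $\omega\ge(t\xi_1-a_1)_+$. The derivative of \eqref{eq:formula} in $a_i$ is $\E[\xi_i/(\omega+a_i)]$, and $\partial_za_i=-\sigma_io_{ii}$. This proves the second formula when the $a_i$ are distinct and positive, and the general case follows by continuity.
\end{proof}

\begin{rem}
Parametrising by the kernel is a familiar device \cite{EKS}. Replacing each $\xi_i$ by $1$ in \eqref{eq:formula} gives the known formula for the Fuglede--Kadison determinant of $Y$ plus a free circular element; see \cite{Zh}.
\end{rem}

Let $w=w(t,Y)$ be the positive solution of
\begin{equation}\label{eq:w}
 T(w)+\frac1w=\frac1t .
\end{equation}
Then $t<w\le(N+1)t$. We write $D^k$ for the $k$th real differential in $Y$.

\begin{lemma}\label{lem:smooth}
For all $N\ge2$, $Y$ and $t>0$ we have $|L_t(Y)-\log p(w)+w/t|\lesssim\log N$. If $\|h_0\|_w\le\frac1{10}$, then
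\begin{align}
 \big|D^kL_t(Y+h_0)[h_1,\dots,h_k]\big|&\lesssim\log N\prod_j\|h_j\|_w,&&k\ge2,\label{eq:Dk}\\
 \big|D^k(t\partial_tL_t)(Y+h_0)[h_1,\dots,h_k]\big|&\lesssim\frac wt\log\Big(2+\frac{a_1}t\Big)\prod_j\|h_j\|_w,&&k\ge0.\label{eq:Dkt}
\end{align}
Here $w$ and the norms are those of $Y$, and the constants depend only on $k$. Moreover $DL_t(Y)[h]=2\re\tr B_wh+O(\|h\|_w\log N)$.
\end{lemma}
\begin{proof}
The maximum in \eqref{eq:formula} exceeds the value at $u=w$ by
\[
 \int_0^w\big(t^{-1}-T^\xi(u)\big)_+du+\int_w^\infty\big(T^\xi(u)-t^{-1}\big)_+du .
\]
The integral $\frac1{2\pi i}\int_{\re s=c}e^{sx}s^{-2}ds$ equals $x_+$ for $c>0$ and $(-x)_+$ for $c<0$. Also $\E[e^{-sT^\xi(u)}]=p(u)/p(u+s)$ when $\re(u+s)>0$. Taking $s=v-u$ with $\re v=w$, we get
\begin{equation}\label{eq:contour}
 L_t=\log p(w)-\frac wt+\int_0^\infty\frac{du}{2\pi i}\int_{\re v=w}\frac{q(u,v)-\mathbf 1_{u<2w}}{(v-u)^2}\,dv,\qquad q=e^{(v-u)/t}\,\frac{p(u)}{p(v)} .
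\end{equation}
The indicator contributes nothing to the inner integral. The same inversion with $s^{-1}$ in place of $s^{-2}$, applied to $\E[\omega]=\int_0^\infty\Pro\{T^\xi(u)>1/t\}\,du$, gives
\begin{equation}\label{eq:contour2}
 t\partial_tL_t=\frac wt-\frac1t\int_0^\infty\frac{du}{2\pi i}\int_{\re v=w}\frac{q(u,v)}{v-u}\,dv .
\end{equation}

Both formulae hold for any $w>0$, so we may use them at $Y+h$ with the value of $w$ that belongs to $Y$. We complexify them by replacing $p$ with
\[
 p_h(u)=\det\big(u+(Y^*+h')(Y+h)\big),
\]
where $h$ and $h'$ are independent matrices, and write $q_h$ for the resulting $q$. With $S=\diag(Q_w^{1/2},P_w^{1/2})$ we have $p_h(u)=p(w)\det(M_u+E)$, where
\[
 M_u=S\begin{pmatrix}\sqrt u&Y\\-Y^*&\sqrt u\end{pmatrix}S,\qquad E=S\begin{pmatrix}0&h\\-h'&0\end{pmatrix}S .
\]
Assume that $\|E\|_\HS\le\frac14$. Put $b_i=a_i+w$, $\gamma_i=\sigma_i(l_i^*hr_i+r_i^*h'l_i)/b_i$ and $\gamma=\sum_i\gamma_i$. Then $\sum_i|\gamma_i|^2\le2\|E\|_\HS^2$. In the singular bases $M_u$ is the direct sum of the blocks $b_i^{-1/2}\big(\begin{smallmatrix}\sqrt u&\sigma_i\\-\sigma_i&\sqrt u\end{smallmatrix}\big)$.

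For $u\ge0$ we have $\|M_u+E\|^2_\HS=2N+2(u-w)T(w)+2\re\gamma+\|E\|_\HS^2$. Any $2N\times2N$ matrix satisfies $|\det M|\le\exp(\frac12\|M\|_\HS^2-N)$. So \eqref{eq:w} gives
\begin{equation}\label{eq:upper}
 e^{(w-u)/t}|p_h(u)|\lesssim p(w)\,e^{\re\gamma-u/w}.
\end{equation}

For $\re v\ge w/2$ we have $|\sqrt v\pm i\sigma_i|^2\ge\re v+a_i/2\ge b_i/2$, so that $\|M_v^{-1}\|\le\sqrt2$. Hence $p_h(v)\ne0$, and
\begin{equation}\label{eq:logp}
 \log\frac{p_h(v)}{p(v)}=\tr M_v^{-1}E+O(1)=\sum_i\frac{\gamma_ib_i}{v+a_i}+O(1).
\end{equation}
Let $v=w+iy$ and $c_i=|y|/|v+a_i|$. The last sum differs from $\gamma$ by at most $\sum_i|\gamma_i|c_i$. Furthermore
\[
 |v+a_i|/b_i=(1-c_i^2)^{-1/2}\ge e^{c_i^2/2}\ge e^{|\gamma_i|c_i-|\gamma_i|^2/2}.
\]
Using this for $i\ge2$, we obtain $|p_h(v)|\gtrsim p(w)e^{\re\gamma}|v+a_1|/b_1$. Together with \eqref{eq:upper} this yields
\begin{equation}\label{eq:q}
 |q_h(u,v)|\lesssim e^{-u/w}\,\frac{b_1}{|v+a_1|}\le e^{-u/w}.
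\end{equation}

Since $p_h$ has no zeroes in $\re v\ge w/2$, its logarithmic derivative is at most $4N/w$ within distance $w/4$ of $w$. Thus $|q_h-1|\lesssim N|u-v|/w$ when $|u-v|\le w/(4N)$. By this and \eqref{eq:q}, the double integral in \eqref{eq:contour} converges absolutely and is $O(\log N)$. The one in \eqref{eq:contour2} is $O(w\log(2+a_1/w))$. Both are holomorphic in $(h,h')$. So is $\log(p_h(w)/p(w))-\gamma$, which is $O(1)$ by \eqref{eq:logp}. Finally $\gamma$ is linear, and for $h'=h^*$ we have $\gamma=2\re\tr B_wh$ and $\|E\|_\HS=\sqrt2\|h\|_w$. The lemma now follows from Cauchy's estimates.
\end{proof}

\begin{rem}
Since $\|h\|_w\le t^{-1/2}\|h\|_\HS$, for $t\ge N^{-2}$ each derivative of $L_t$ of positive order is bounded by a power of $N$, uniformly in $Y$. This allows us to take expectations in $\prec$-estimates below.
\end{rem}

\section{The increment along a curve}

\subsection{From curves to sets}\label{sec:sets}
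We first deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:arg}. Among parallel lines, or concentric circles, all but countably many almost surely contain no eigenvalue. We use only such lines and circles. Let $\Omega_0$ be a square that contains the unit disc and lies in $\{|z|\le5\}$. For $\Omega\in\cA_k$ the boundary of $\sqrt N(\Omega\cap\Omega_0)$ is a curve. By the argument principle and Green's formula, Theorem~\ref{thm:arg} gives
\[
 (\mu_N-\mu_\infty)(\Omega\cap\Omega_0)\prec N^{-3/4}.
\]
The same holds for $\Omega_0$ itself, so $\mu_N(\C\setminus\Omega_0)\prec N^{-3/4}$. There is a family of $N^C$ half-planes and discs of radius at most $\frac23$ (we include the empty set) with the following property: inside $\Omega_0$, every member of $\cA_1$ lies between two sets of the family whose areas differ by at most $1/N$. A union bound over the $k$-fold intersections of these sets proves \eqref{eq:main}.

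For the lower bound in (ii) we use the Fourier method of Beck and Montgomery (see \cite[Chapter 6]{Mon}). Take any $N$ points, put $\sigma=N(\mu_N-\mu_\infty)$, and suppose that $|\sigma|\le D$ on half-planes. At most $4D$ points lie outside $\Omega_0$. Moving them to the origin replaces $D$ by at most $5D$. Apply Plancherel's theorem to each one-dimensional projection of $\sigma$, and integrate over the directions. With $g_r$ the Gaussian probability density of width $r$, this gives
\[
 D^2\gtrsim\int_{\R^2}|\widehat\sigma(\zeta)|^2|\zeta|^{-3}\,d\zeta\gtrsim r^3\|\sigma*g_r\|_2^2 .
\]
Now $\|N\mu_N*g_r\|_2^2\gtrsim N/r^2$, while $\|N\mu_\infty*g_r\|_2^2\le N^2$. Taking $r=c/\sqrt N$ with a small $c$ gives $D\gtrsim N^{1/4}$.

\subsection{Reduction to a fixed depth}
We turn to Theorem~\ref{thm:arg}. If $\Gamma$ is shorter than $1$, then Lemmas~\ref{lem:pot} and~\ref{lem:local} suffice. Otherwise cut $\Gamma$ into arcs with lengths in $[\frac12,1]$.

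Consider first the arcs that meet $\{|z|\ge\sqrt N-N^\eps\}$. Cover them by discs $D(z_0,r)$ with $z_0\in\Gamma$ and $r=\max\{1,(|z_0|-\sqrt N)/8\}$, choosing the centres of the discs with $r\simeq2^j$ to be $c2^j$-separated. Since $\Gamma$ is connected, \eqref{eq:tang} shows that there are $O\big(1+2^{-j}(2^j+N^\eps)^{1/2}N^{1/4}\big)$ of these. Lemma~\ref{lem:local} applies to each disc with $\varphi=L_0$ and $M\prec1$. These arcs therefore contribute $O_\prec(N^{1/4+\eps})$.

The remaining arcs fall into $O(\log N)$ classes, each consisting of points of some depth $d\in[N^\eps,\sqrt N]$. Since $\eps$ is arbitrary, it is enough to treat one class, and \emph{from now on $\Gamma$ denotes the union of its arcs}. Then
\begin{equation}\label{eq:ell}
 \mathrm{length}(\Gamma)\lesssim\ell:=d^{1/2}N^{1/4}=\sqrt{\kappa N},\qquad \mathrm{length}(\Gamma\cap D(z,r))\lesssim r .
\end{equation}
Define
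\[
 t_0=u_0/d,\qquad t_1=u_0d=N^{-1/2},
\]
and write $t=mu_0$ for $t\in[t_0,t_1]$, so that $1/d\le m\le d$. Put
\[
 F_t(X)=\int_\Gamma\im\big((\partial_zL_t(X-z)-\bar z)\,dz\big).
\]
Our goal is $F_0(X)\prec N^{1/4}$. The effect of a very small singular value is measured by
\[
 \theta(z)^2=1+\frac{u_0}{\sigma_1(X-z)^2+t}\le1+\frac1m,\qquad \Theta_t(X)=\int_\Gamma\theta^2\,|dz| .
\]

Let $\nu_0$ be the law of $\chi$. Let $\tilde\nu$ be the law of a variable that equals $2\chi$ with probability $\frac18$ and $0$ otherwise. Put $\nu_s=(1-2s)\nu_0+2s\tilde\nu$, and let $X_s$ have iid entries with law $\nu_s$. All moments of $\nu_s$ of order at most three agree with those of $\chi$, except that $\int|x|^2d\nu_s=1-s$.

For $0\le s\le t_1$ the point $z/\sqrt{1-s}$ still has depth $d$. Hence the estimates of Section~\ref{sec:res} apply to $X_s-z$ after rescaling. We keep the letter $\tau$ for the rescaled function, and the second part of Lemma~\ref{lem:lr} becomes
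\begin{equation}\label{eq:Bs}
 \tr B_u=-\frac{\bar z}{1-s+1/\tau(u)}+O_\prec(d^{-1/2}),\qquad u\simeq u_0d^2 .
\end{equation}

We also need the size of $w=w(t,X_s-z)$. If $m\ge N^\delta$, then (R1), \eqref{eq:tau2} and \eqref{eq:w} give $w\simeq u_0m^2$ with overwhelming probability. The ratio $w/t=1+wT(w)$ increases with $t$ and is at least $1$. It follows that
\begin{equation}\label{eq:wsize}
 w/t\prec1\quad(m\le2),\qquad u_0m^2\prec w\quad(m\ge1).
\end{equation}

The two main estimates are the following. They are proved in Section~\ref{sec:flow}.

\begin{lemma}\label{lem:Theta}
Uniformly in $t_0\le t\le t_1$ and $0\le s\le t$, we have $\Theta_t(X_s)\prec\ell$.
\end{lemma}

\begin{lemma}\label{lem:F}
We have $F_{t_0}(X)\prec N^{1/4}$.
\end{lemma}

Granting them, it remains to compare $F_0(X)$ with $F_{t_0}(X)$. Take $\delta<\eps$, and call an arc \emph{bad} if $a_1\le N^\delta t_0$ at one of its points.

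At a point of any other arc, (R1) and \eqref{eq:tau2} give
\[
 \sum_i1/a_i\le(1+u_0/a_1)\,T(u_0)\prec N^{-\delta}/t_0 .
\]
So $\omega=0$ unless $\max_i\xi_i\ge N^{\delta/2}$. By \eqref{eq:derivs}, $|\partial_zL_{t_0}-\partial_zL_0|\le t_0^{-1/2}\,\E[\mathbf 1_{\omega>0}\sum_i\xi_i]$, which is smaller than any power of $N$.

Next we count the bad arcs. From $\sigma_1(Y-\zeta)\le|(Y-\zeta)r_1|$ we see that, wherever $\sigma_1>0$, its upper derivative with respect to arc length is at most $|o_{11}|$. Where $a_1\le u_0$, Lemma~\ref{lem:lr} gives $|o_{11}|^2\le N^\delta u_0$. Hence a bad arc contains a subarc of length $(t_0/u_0)^{1/2}=d^{-1/2}$ on which $a_1\le4N^\delta t_0$. This subarc contributes at least $cN^{-\delta}d^{1/2}$ to $\Theta_{t_0}(X)$. By Lemma~\ref{lem:Theta} the number of bad arcs is
\[
 O_\prec(N^\delta\ell d^{-1/2})=O_\prec(N^{1/4+\delta}).
\]

Finally, Lemma~\ref{lem:smooth} gives
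\[
 L_0\le L_{t_0}\le\log p(w)+O(\log N)\le\log p(u_0)+wT(u_0)+O(\log N).
\]
By \eqref{eq:wsize} and Lemma~\ref{lem:pot} the right-hand side is $\cU+O_\prec(1)$. So Lemma~\ref{lem:local}, with $r=1$ and $M\prec1$, applies to both $L_0$ and $L_{t_0}$. Every arc thus contributes $O_\prec(1)$ to $F_0$ and to $F_{t_0}$. We conclude that $F_0(X)-F_{t_0}(X)\prec N^{1/4}$, and Theorem~\ref{thm:arg} follows.

\subsection{Proof of Lemmas~\ref{lem:Theta} and~\ref{lem:F}}\label{sec:flow}
Both lemmas come from one differential inequality for moments.

\medskip\noindent{\bf The differential inequality.}
Let $Z_t(X)$ be a real solution of $\partial_tZ_t=\cL Z_t$ which is bounded by $N^C$, together with its first four derivatives in $X$. Suppose that, at $X_s$,
\[
 t\sum_{a,b}|\partial_{ab}Z_t|^2\prec V .
\]
Suppose also that, for $1\le k\le4$, the derivatives of $Z_t$ of order $k$ in the entry $(a,b)$ are $O_\prec(\alpha_k)$ at all $(a,b)$-modifications of $X_s$. Here $V,\alpha_k\le N^C$ may be random. Put $\zeta=|Z_t(X_s)|+\alpha_1+\alpha_2$. We claim that for even $n\ge4$ and large $N$,
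\begin{equation}\label{eq:flow}
 t\,\big|(\partial_t+\partial_s)\,\E[Z_t(X_s)^n]\big|\le N^\delta\,\E\Big[tN^2\alpha_4\,\zeta^{n-1}+\big(V+tN^2(\alpha_2^2+\alpha_1\alpha_3)\big)\zeta^{n-2}\Big]+1 .
\end{equation}

To see this, regard $Z_t^n$ as a function $\phi(x)$ of the entry $(a,b)$. Let $\phi^*_{ab}$ be the maximum of its fourth derivatives on $|x|\le N^\delta$. Up to errors smaller than any power of $N$, Taylor's formula gives
\[
 \partial_s\int\phi\,d\nu_s=-\partial\db\phi(0)+O(\phi^*_{ab})=-\int\partial\db\phi\,d\nu_s+O(\phi_{ab}^*).
\]
The first equality uses the choice of moments of $\nu_s$, and the second uses that its mean is zero. We sum over $a,b$ and add the $t$-derivative, which is $n\E[Z_t^{n-1}\cL Z_t]$. This gives
\[
 (\partial_t+\partial_s)\,\E[Z_t^n]=-n(n-1)\,\E\Big[Z_t^{n-2}\sum_{a,b}|\partial_{ab}Z_t|^2\Big]+O\Big(\sum_{a,b}\E[\phi^*_{ab}]\Big).
\]
At a modification, up to factors $N^{C\delta}$, we have $|Z_t|\le\zeta$ and $|\partial_{ab}Z_t|\le\min(\alpha_1,g_{ab})$, where $g_{ab}=|\partial_{ab}Z_t(X_s)|+\alpha_2$. By the chain rule, $\phi^*_{ab}$ is at most $N^{C\delta}$ times $\alpha_4\zeta^{n-1}+(\alpha_1\alpha_3+g_{ab}^2)\zeta^{n-2}$. Since $\delta$ is arbitrary, \eqref{eq:flow} follows.

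\medskip\noindent{\bf Estimating the gradient.}
Let $Y=X_s-z$. Since $w\ge t$, we have $P_w\le\theta P_{u_0}$ and $Q_w\le\theta Q_{u_0}$. Lemmas~\ref{lem:weights} and~\ref{lem:lr} and \eqref{eq:wsize} give
\begin{equation}\label{eq:norms}
 \|\mathrm{Id}\|_w\prec\theta,\qquad\|e_{ab}\|_w\prec\theta N^{-1/2},\qquad\|P_w\|=\|Q_w\|\prec\frac{\theta}{(1+m)\sqrt{u_0}} .
\end{equation}
As $\theta\lesssim N^{1/4}$, every modification of $X_s$ is within the range of Lemma~\ref{lem:smooth}.

Suppose that $Z=\int_\Gamma\psi_z\,|dz|$, where $\psi_z$ is real and $|D\psi_z[h]|\le\beta(z)\|h\|_w$. Then the gradient of $\psi_z$ has the form $Q_w^{1/2}MP_w^{1/2}$ with $\|M\|_\HS\le\beta(z)$. The inner product of the gradients at $z$ and $z'$ is therefore at most
\[
 \beta\beta'\,\big\|Q_w^{1/2}Q_{w'}'^{1/2}\big\|\,\big\|P_w^{1/2}P_{w'}'^{1/2}\big\| .
\]
The square of the first norm is at most $\|Q_w\|\|Q'_{w'}\|$, and also at most $\tr Q_wQ'_{w'}$. The second norm is similar. By \eqref{eq:norms} and Lemma~\ref{lem:weights}, the inner product is $O_\prec(\beta\theta\beta'\theta'\,k(z,z'))$, where
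\[
 k(z,z')=\min\Big\{\frac1{u_0(1+m)^2},\frac N{|z-z'|^2}\Big\}.
\]
By \eqref{eq:ell}, $\int_\Gamma k(z,z')\,|dz'|\lesssim(1+m)^{-1}\sqrt{N/u_0}$. Schur's test now gives
\begin{equation}\label{eq:grad}
 t\sum_{a,b}|\partial_{ab}Z|^2\prec\frac1{\sqrt\kappa}\,\frac m{1+m}\int_\Gamma\beta^2\theta^2\,|dz| .
\end{equation}
This takes the place of the covariance computation in \cite{BS}.

\medskip\noindent{\bf Estimating $\Theta_t$.}
If $t\ge u_0$, then $\theta^2\le2$ and there is nothing to prove. For $t\le2u_0$ consider
\[
 W_t(X)=u_0\int_\Gamma\partial_tL_t(X-z)\,|dz|,
\]
which is a non-negative solution of the heat equation. At a point where $\theta^2>2$ there is $r=2^jt\le2u_0$ with $a_1+t\le r\le2(a_1+t)$. Then \eqref{eq:derivs} gives $u_0\partial_rL_r\gtrsim\theta^2$. Hence
\begin{equation}\label{eq:ThetaW}
 \Theta_t\lesssim\ell+\sum_{j\ge0\colon2^jt\le2u_0}W_{2^jt}.
\end{equation}
Fix an even $n\ge4$, and put
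\[
 M=\ell+\sup\big\{\|W_t(X_s)\|_{L^n}\colon t_0\le t\le2u_0,\ 0\le s\le t\big\}.
\]
By \eqref{eq:ThetaW}, $\|\Theta_t(X_s)\|_{L^n}\lesssim M\log N$ in the same range.

We apply \eqref{eq:flow} to $W_t$, writing $\Theta=\Theta_t(X_s)$. By \eqref{eq:Dkt} and \eqref{eq:wsize}, the $k$th differential of the integrand is $O_\prec(m^{-1}\prod_j\|h_j\|_w)$. We use \eqref{eq:norms} with $\theta^2\lesssim1/m$, and \eqref{eq:grad} with $\beta\prec1/m$, noting that $1/(m\sqrt\kappa)\le\ell$. We may then take
\[
 V=\ell\,\Theta,\qquad\alpha_1=\frac\Theta{m\sqrt N}\le\Theta,\qquad\alpha_k=\frac\Theta{(mN)^{k/2}}\quad(k\ge2).
\]
Since $m\kappa\ge N^{-1/2}$, we have $tN^2=mN/\kappa\le m^2N^{3/2}$. Thus
\[
 tN^2\alpha_4\le N^{-1/2}\Theta,\qquad tN^2(\alpha_2^2+\alpha_1\alpha_3)\lesssim N^{-1/4}\Theta^2 .
\]
At $t=2u_0$ we have $W_t\prec\ell$, by \eqref{eq:Dkt} with $k=0$. Integrate \eqref{eq:flow} up to this time along a line $t-s=\mathrm{const}$, which stays in our range, and apply H\"older's inequality. We obtain
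\[
 M^n\le N^{2\delta}\big(\ell M^{n-1}+N^{-1/4}M^n\big).
\]
Hence $M\lesssim N^{2\delta}\ell$. As $n$ and $\delta$ are arbitrary, Lemma~\ref{lem:Theta} follows from Markov's inequality.

\medskip\noindent{\bf Estimating $F_{t_1}$.}
Let $t=t_1$ and $s=t_1-t_0$. We claim that
\begin{equation}\label{eq:end}
 \partial_zL_t(X_s-z)-\bar z\prec d^{-1/2}\qquad(z\in\Gamma).
\end{equation}
With overwhelming probability $w\simeq u_0d^2=td$. By (R1) and \eqref{eq:w}, $t\,\tau(w)=1+O_\prec(1/d)$. Take $\delta<\eps/2$, and let $I$ be the interval $|u-w|\le N^\delta d^{-1/2}w$.

By \eqref{eq:tau} and (R1), at the two endpoints of $I$ the quantity $tT(u)-1$ has opposite signs and modulus $\gtrsim N^\delta d^{-1/2}$. Conditionally on $X_s$, each $L^n$ norm of $t(T^\xi(u)-T(u))$ is $\lesssim t\,(T(u)/u)^{1/2}\simeq d^{-1/2}$. Hence $\omega\in I$ with overwhelming conditional probability. The opposite event may be ignored in \eqref{eq:derivs}, since $\xi_i\sigma_i/(\omega+a_i)\le(\xi_i/t)^{1/2}$.

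For $\omega\in I$, the sum in \eqref{eq:derivs} is $\tr B_\omega+g(\omega)$, where
\[
 g(u)=\sum_i(\xi_i-1)\frac{\sigma_io_{ii}}{u+a_i}.
\]
On $I$ we have $1-s+1/\tau(u)=1+O(N^\delta d^{-1/2}t)$. Since $|z|t\le1$, \eqref{eq:Bs} gives $\tr B_u=-\bar z+O_\prec(N^\delta d^{-1/2})$ throughout $I$. As for $g$, the variable $g(w)$ has conditional mean zero. By Lemma~\ref{lem:lr}, the conditional second moment of $g'(u)$ for $u\in I$ is
\[
 \sum_i\frac{a_i|o_{ii}|^2}{(u+a_i)^4}\le\frac{\tr P_{u_0}Q_{u_0}}{u^2}\prec\frac1{w^2}.
\]
So $\int_I|g'|$, which bounds $|g(\omega)-g(w)|$, has conditional mean $O_\prec(N^\delta d^{-1/2})$. This proves \eqref{eq:end}. Integrating over $\Gamma$, we get
\begin{equation}\label{eq:Fend}
 F_{t_1}(X_{t_1-t_0})\prec\ell d^{-1/2}=N^{1/4}.
\end{equation}

\medskip\noindent{\bf Estimating $F_{t_0}$.}
We apply \eqref{eq:flow} to $F_t$, with $s=t-t_0$. Up to a constant term, the integrand of $F_t$ is a derivative of $L_t$ in the direction of a bounded multiple of the identity. By \eqref{eq:Dk} and \eqref{eq:norms}, its $k$th differential is $O_\prec(\theta\prod_j\|h_j\|_w)$ for $k\ge1$. Put $\vartheta^2=1+1/m$, so that $\theta\le\vartheta\lesssim N^{1/4}$. By \eqref{eq:grad} with $\beta\prec\theta$, and by Lemma~\ref{lem:Theta}, we may take
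\[
 V=\ell/\sqrt\kappa=\sqrt N,\qquad\alpha_k=N^{-k/2}\vartheta^{k-1}\ell .
\]
Now $\ell\le\sqrt N$ and $t\vartheta^2=t+u_0\le2N^{-1/2}$. Therefore
\[
 \alpha_1+\alpha_2\lesssim1,\qquad tN^2\alpha_4\lesssim N^{1/4},\qquad tN^2(\alpha_2^2+\alpha_1\alpha_3)\lesssim\sqrt N .
\]
Let $M=N^{1/4}+\sup_{t_0\le t\le t_1}\|F_t(X_{t-t_0})\|_{L^n}$. Integrating \eqref{eq:flow} up to $t_1$ and using \eqref{eq:Fend}, we obtain $M^n\le N^{1/4+2\delta}M^{n-1}$. Since $X_0$ has the law of $X$, this proves Lemma~\ref{lem:F}.

\section{Left and right singular vectors}\label{sec:lr}
Only Lemma~\ref{lem:lr} is still to be proved. We use the cumulant expansion of \cite{KKP}, in the high-moment form of \cite{HKR}, together with a bootstrap.

\subsection{Integration by parts}
For functions $\Xi_{ab}$ of $X$ write
\[
 \mathcal D(\Xi)=\sum_{a,b}\big(x_{ab}\Xi_{ab}-\db_{ab}\Xi_{ab}\big).
\]
Given another function $Z$, a \emph{term of type $j$} is a sum
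\[
 \sum_{a,b}(D_0\Xi_{ab})(D_1Z_1)\cdots(D_jZ_j).
\]
Here each $Z_i$ is $Z$ or $\bar Z$, and the $D_i$ are monomials in $\partial_{ab}$ and $\db_{ab}$, with $D_1,\dots,D_j$ of positive degree. The \emph{degree} of the term is the total degree of the $D_i$. In a term of degree three we replace each summand by its maximum modulus over all $(a,b)$-modifications. The two terms with $j=1$, $D_0=1$ and $D_1=\db_{ab}$ are called \emph{Gaussian}.

\begin{lemma}\label{lem:stein}
Let $Z$, $\Xi_{ab}$ and their first three derivatives be bounded by $N^C$, and let $\Lambda\ge N^{-C}$ be deterministic. Suppose that
\begin{enumerate}
\item[(a)] $Z-\mathcal D(\Xi)\prec\Lambda+N^{-c}|Z|$ for some $c>0$;
\item[(b)] $\partial_{ab}Z$ and $\db_{ab}Z$ are $O_\prec(\Lambda)$ at all $(a,b)$-modifications;
\item[(c)] each term of type $j$ that is Gaussian, or has degree two or three, is $O_\prec(\Lambda^{j+1})$.
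\end{enumerate}
Then $Z\prec\Lambda$.
\end{lemma}
\begin{proof}
By Taylor's formula, $\E[x_{ab}\phi]-\E[\db_{ab}\phi]$ is a fixed linear combination of the means of the second derivatives of $\phi$ in $x_{ab}$, plus an error. Up to a constant and a negligible quantity, the error is at most the mean of the maximum of the third derivatives over modifications. Apply this to $\phi=\Xi_{ab}Z^{n-1}\bar Z^n$ and sum over $a,b$. By (b), a modification changes $Z$ by $O_\prec(N^\delta\Lambda)$. So the hypotheses give
\[
 \E[|Z|^{2n}]\le N^{C\delta}\Big(N^{-c}\,\E[|Z|^{2n}]+\sum_{j=1}^{2n}\Lambda^j\,\E[|Z|^{2n-j}]\Big),
\]
and the lemma follows from the inequalities of H\"older and Markov.
\end{proof}

\subsection{The bootstrap}
Let $z$ have depth $d$. Fix $0<\eps'<\eps$ and put $u_1=N^{2\eps'}u_0$. For $u_1\le u\le N$ write
\[
 n=u\tau(u),\qquad\rho=\tau(u)\sqrt{u/N},\qquad n_*=\min(n,d).
\]
By \eqref{eq:tau},
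\begin{equation}\label{eq:rel}
 n_*\gtrsim N^{\eps'},\qquad\sqrt\kappa\lesssim\rho\lesssim1,\qquad\sqrt N\rho\gtrsim d,\qquad N\lesssim u\tau^3,
\end{equation}
and $\rho$ increases with $u$ up to a constant factor.

Suppose that $\tr P_{u_1}Q_{u_1}\prec\cK$ for a deterministic $\cK\in[1,N^2]$. This is trivially true for $\cK=N^2$. We will show that, for $u_1\le u'\le u\le N$,
\begin{align}
 \tr B_u^*+\frac{z\tau}{1+\tau}&\prec\sqrt{\cK/n_*},\label{eq:A}\\
 \sqrt{uu'}\,\tr P_u^2Q_{u'}^2&\prec\sqrt\cK+N^{-\eps'/4}\cK .\label{eq:B}
\end{align}
By \eqref{eq:dyadic} and Lemma~\ref{lem:weights}, the right-hand side of \eqref{eq:B} is then a new bound for $\tr P_{u_1}Q_{u_1}$. Iterating gives $\tr P_{u_1}Q_{u_1}\prec1$. We have $\tr P_{u_0}Q_{u_0}\le N^{2\eps'}\tr P_{u_1}Q_{u_1}$ and $\eps'$ is arbitrary, so the first part of Lemma~\ref{lem:lr} follows. The second part is \eqref{eq:A} with $\cK=1$, since $n\simeq d$ for $u\simeq u_0d^2$.

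\medskip\noindent{\bf Chains.}
Put
\[
 H=\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix},\quad J=\begin{pmatrix}0&\mathrm{Id}\\0&0\end{pmatrix},\quad
 G_u=(H-i\sqrt u)^{-1}=\begin{pmatrix}i\sqrt u\,Q_u^2&B_u^*\\B_u&i\sqrt u\,P_u^2\end{pmatrix}.
\]
Fix $v\ge u_1$. A \emph{chain with $r$ links} is a product of $r+1$ matrices $G_u$ or $G_u^*$, with parameters $u\ge v$, separated by factors $J$ or $J^*$.

Let $S=\diag(Q_v^{1/2},P_v^{1/2})$. Then $G_u=SOS$ with $\|O\|\le1$, and $\|SJS\|_\HS^2\prec\cK$. By Lemma~\ref{lem:weights}, the columns of $S$ have squared norm $O_\prec(N^{-1/2})$. A chain $C$ with $r$ links therefore satisfies
\begin{equation}\label{eq:chain}
 C_{xy}\prec\cK^{r/2}N^{-1/2},\qquad\|C\|\prec\cK^{r/2}v^{-1/2},\qquad\|C\|^2_\HS\prec\cK^r\sqrt{N/v}.
\end{equation}
By the Neumann series, at a modification we have $G_u=SOS$ with the same $S$ and $\|O\|\le2$. So \eqref{eq:chain} holds there too.

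In both applications $\Xi_{ab}$ will be an entry of a chain times a constant of size $1/(\sqrt u\,\tau)=1/(\sqrt N\rho)$, and the first derivatives of $Z$ will be sums of entries of chains. Differentiating an entry splits its chain into two, and preserves the total number of links. Let $r$ be the total number of links in a term.

In degree two, the summands are products of three entries. Three of the six indices are $a$ and three are $b$, modulo $N$. Thus either all three entries have one index of each kind, or one does and the other two depend only on $a$ and only on $b$. In the first case we use two Hilbert--Schmidt norms and one entry bound. In the second case the sum is a bilinear form, and we use the operator norm. In degree three there are four entries, and we bound each of them. By \eqref{eq:chain} we get
\begin{equation}\label{eq:terms}
 \text{degree two:}\quad O_\prec\Big(\frac{\cK^{r/2}}{\rho\sqrt{Nv}}\Big),\qquad\quad\text{degree three:}\quad O_\prec\Big(\frac{\cK^{r/2}}{\rho\sqrt N}\Big).
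\end{equation}

\medskip\noindent{\bf Proof of estimate \eqref{eq:A}.}
We drop the index $u$. Let $Z$ be the left-hand side of \eqref{eq:A}, and take $\Xi_{ab}=(P^2)_{ba}/(1+\tau)$, $v=u$ and $\Lambda=\sqrt{\cK/n_*}$. Direct differentiation gives
\begin{equation}\label{eq:rules}
 \db_{ab}P^2=-P^2e_{ba}B^*,\quad\db_{ab}Q^2=-B^*e_{ba}Q^2,\quad\db_{ab}B=uP^2e_{ba}Q^2,\quad\db_{ab}B^*=-B^*e_{ba}B^* .
\end{equation}
Since $X=Y+z$, we find
\[
 (1+\tau)\,\mathcal D(\Xi)=(1+T)\tr B^*+zT=(1+T)Z+z\,\frac{T-\tau}{1+\tau}.
\]
By (R1) and \eqref{eq:rel},
\[
 Z-\mathcal D(\Xi)\prec\frac{|Z|}n+\frac{\sqrt N}{u\tau^2}\lesssim\frac{|Z|}n+\frac1{\sqrt n},
\]
which is (a). Condition (b) follows from \eqref{eq:chain}.

The Gaussian terms are $-\tr(B^*P^2B^*)/(1+\tau)$ and $u\tr(P^4Q^2)/(1+\tau)$. In the singular bases, both numerators are seen to be at most $u^{-1}\tr PQ$ in modulus. So these terms are $O_\prec(\cK/n)$.

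In the other terms $r=j$, and both bounds in \eqref{eq:terms} are $O_\prec(\cK^{j/2}/n_*)$. This is enough for $j\le1$. For $j\ge2$ we use $\|GJG\|_\HS+\|GJ^*G\|_\HS\prec\sqrt{\cK/u}$. It shows that the root mean square over $a,b$ of a first derivative of $Z$, maximised over modifications, is
\[
 O_\prec\Big(\frac{\sqrt\cK}{N\sqrt u}+\frac{\sqrt\cK}N\Big)=O_\prec\Big(\sqrt{\frac\cK N}\cdot\frac\rho{n_*}\Big).
\]
This improves on \eqref{eq:chain} by the factor $\rho/n_*$. A term of degree three with $j\ge2$ contains a first derivative of $Z$, so it is $O_\prec(\cK^{j/2}/n_*^2)$. A term of degree two with $j=2$ contains two first derivatives, and $\Xi_{ab}\prec1/(N\rho)$, so it is $O_\prec(\cK/n_*^2)$. Thus (c) holds, and Lemma~\ref{lem:stein} gives \eqref{eq:A}.

\medskip\noindent{\bf Proof of estimate \eqref{eq:B}.}
Primes now refer to the parameter $u'$. Let $Z$ and $\Lambda$ be the two sides of \eqref{eq:B}, so that $Z=-\tr(G'JGJ^*)$ is real and $Z\prec\cK$. Take $v=u_1$ and
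\[
 \Xi_{ab}=-c\,(Q'^2B)_{ba},\qquad c=\frac{\sqrt{u'/u}}{1+\tau}.
\]
From $BX=\mathrm{Id}-uP^2+zB$ and \eqref{eq:rules} we find
\[
 \mathcal D(\Xi)=\frac{1+T}{1+\tau}\,Z-c\,T(u')-c\,(z+\tr B'^*)\tr(Q'^2B).
\]
The first summand is $Z+O_\prec(\cK/n)$, and $c\,T(u')\prec\rho'/\rho\lesssim1$. By \eqref{eq:A}, and since $\tau(u')\ge\tau$, we have $z+\tr B'^*\prec\sqrt N/\tau+\sqrt\cK$. By Cauchy--Schwarz,
\[
 |\tr(Q'^2B)|\le\sum_i\frac{|o_{ii}|}{(a_i+u')^{1/2}}\cdot\frac1{a_i+u}\prec\sqrt{\cK\tau/u}.
\]
The last summand is therefore $O_\prec\big(\sqrt{\cK N/(u\tau^3)}+\cK/\sqrt n\big)$. By \eqref{eq:rel} this proves (a), and (b) again follows from \eqref{eq:chain}.

The Gaussian term is the derivative of $Z$ when $Y^*$ moves in the direction $-cQ'^2B$ and $Y$ is held fixed. Writing each resolvent as $SOS$, we bound it by $O_\prec\big(c\,\cK\,\|P_v^{1/2}Q'^2BQ_v^{1/2}\|\big)$. Now
\[
 P_v^{1/2}Q'^2BQ_v^{1/2}=\big(P_v^{1/2}Q_v^{1/2}\big)\big(Q_v^{-1}Q'^2\big)\big(Q_v^{1/2}P_v^{1/2}\big)B,
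\]
which has norm $O_\prec(\cK/\sqrt{uu'})$. So the Gaussian term is $O_\prec(\cK^2/n)$.

In the terms of degree two and three we have $r=2j+1$ and $j\le3$. By \eqref{eq:rel}, $\rho\sqrt{Nu_1}\gtrsim N^{\eps'}$ and $\rho\sqrt N\gtrsim N^{\eps'}$. Hence \eqref{eq:terms} bounds these terms by $N^{-\eps'}\cK^{j+1}\le\Lambda^{j+1}$. Lemma~\ref{lem:stein} gives \eqref{eq:B}. This proves Lemma~\ref{lem:lr}, and with it Theorems~\ref{thm:main} and~\ref{thm:arg}.

\end{document}
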